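# Directed polymers are almost surely diffusive in the whole weak disorder phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** The invariance principle for directed polymers on $\mathbb Z^d$ is known to hold in probability throughout the weak disorder phase. We prove that it holds almost surely, including at the critical temperature, with no moment assumption on the weights beyond mean one. The convergence is uniform in the length of the polymer, so it also covers the infinite-volume polymer, and it extends to walks attracted to stable laws. For the simple random walk we also prove a quenched Gaussian bound on the maximal displacement, which gives almost sure convergence of all moments.

## 1. Introduction

### 1.1 The model

Let $X$ be a random walk on $\mathbb Z^d$ with i.i.d. increments and $X_0=0$. Its law on the path space $\Omega$ is $P$, with expectation $E$. Let $(\zeta_{k,x})_{k\ge1,\,x\in\mathbb Z^d}$ be i.i.d. nonnegative variables of mean one, with law $\mathbb P$. For bounded measurable $f:\Omega\to\mathbb R$, set
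$$W_N(f)=E\Big[f(X)\prod_{k=1}^N\zeta_{k,X_k}\Big],\qquad W_N=W_N(1),\qquad E_N^\zeta[f]=\frac{W_N(f)}{W_N}.$$
The last expression defines the polymer measure $P_N^\zeta$ when $W_N>0$.

The martingale $W_N$ converges almost surely to a limit $W_\infty$. *Weak disorder* means $\mathbb P(W_\infty>0)>0$. On $\{W_\infty>0\}$, the finite-dimensional marginals of $P_N^\zeta$ converge to those of the *infinite-volume polymer measure* $P^\zeta_\infty$; see (2.2).

In the standard model, $X$ is the simple random walk, $d\ge3$, and $\zeta=e^{\beta\omega-\lambda(\beta)}$, where $\omega$ has all exponential moments. Weak disorder then holds exactly for $\beta\le\beta_c$, the critical point included [CY, JL1, JL2]. The martingale is bounded in $L^2$ for $\beta<\beta_2$, and $\beta_2<\beta_c$ whenever $\beta_2$ is finite (see the references in [J3]).

### 1.2 Previous results

**Almost sure convergence.** In the $L^2$ region, almost sure diffusivity and the central limit theorem are due to Imbrie and Spencer [IS], Bolthausen [Bo], and Song and Zhou [SZ]. The invariance principle there is due to Albeverio and Zhou [AZ].

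Beyond that region, Junk [J2] proved an almost sure central limit theorem for the endpoint in two related models. One is the Brownian polymer in an upper bounded Poisson environment, where the proof uses shear invariance. The other has bounded bond disorder, $\beta<\beta_c$, and Lebesgue-almost every small drift. As noted in [J2], this does not cover the symmetric lattice walk.

**Convergence in probability.** Comets and Yoshida [CY] proved the invariance principle in probability in the whole weak disorder phase of the standard model. Wei [We] proved a version for stable walks. Lacoin [L] gave a short proof that needs only $\mathbb E\zeta=1$.

**Local limit theorems.** Junk [J3] proved a local limit theorem in $L^p$, with polynomial estimates, when $W_N$ is bounded in $L^p$ for some $p>1+2/d$. This hypothesis fails at $\beta_c$. Junk and Lacoin [JL3] recently proved the $L^p$ local limit theorem for all $\beta\le\beta_c$, and used it to obtain a fixed-endpoint analogue of the theorem of [CY].

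To my knowledge, almost sure convergence in the whole weak disorder phase has remained open, even for the endpoint in the standard model with bounded disorder.

### 1.3 Results

Let $|\cdot|$ be the $\ell^1$ norm. We make the following assumption on the walk.

**(A)** There are $b\in\mathbb R^d$ and a positive nondecreasing sequence $a_n\to\infty$ such that, with $S_n=X_n-nb$, the law of $S_n/a_n$ converges to a law that is not supported on an affine hyperplane.

Classically, $a_n$ is then regularly varying with index $1/\alpha$ for some $\alpha\in(0,2]$. Moreover, under $P$, the process
$$X^{(n)}=(S_{\lfloor nt\rfloor}/a_n)_{t\in[0,1]}$$
converges in law to a strictly $\alpha$-stable Lévy process $Z$, in $\mathbb D=D([0,1],\mathbb R^d)$ with the $J_1$ topology [Sk]. For the simple random walk, $b=0$, $a_n=\sqrt n$, and $Z$ is a Brownian motion $B$ with covariance $I_d/d$.

**Theorem 1.** *Assume (A) and weak disorder. Almost surely on $\{W_\infty>0\}$, for every bounded continuous $\varphi:\mathbb D\to\mathbb R$,*
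$$\lim_{n\to\infty}\ \sup_{0\le N\le\infty}\Big|E_N^\zeta\big[\varphi(X^{(n)})\big]-\mathbf E[\varphi(Z)]\Big|=0.$$

The case $N=n$ upgrades the invariance principles of [CY] and [L] to almost sure convergence. The case $N=\infty$ is a quenched invariance principle for the infinite-volume polymer.

For the simple random walk we can also treat unbounded functionals. Let $\bar X^{(n)}\in C([0,1],\mathbb R^d)$ be the linearly interpolated version of $X^{(n)}$.

**Theorem 2.** *Let $X$ be the simple random walk and assume weak disorder. There is $c>0$, depending only on $d$, such that almost surely on $\{W_\infty>0\}$ the following hold.*

*(i) There is $C(\zeta)<\infty$ such that, for all $n\ge1$ and $R\ge0$,*
$$P_n^\zeta\Big(\max_{k\le n}|X_k|\ge R\sqrt n\Big)\le C(\zeta)\,e^{-cR^2}.$$

*(ii) We have $E_n^\zeta[\varphi(\bar X^{(n)})]\to\mathbf E[\varphi(B)]$ for every continuous $\varphi$ that satisfies $|\varphi(w)|\le C'\exp(c'\sup_t|w_t|^2)$ for some $C'<\infty$ and $c'<c$. In particular, $E_n^\zeta[\|X_n\|_2^2]/n\to1$.*

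### 1.4 Method

The proof in [L] bounds the effect of the environment between times $m$ and $n$ by $\mathbb E|W_n-W_m|$. These errors are not known to be summable along geometric sequences. We use instead the Hellinger-type quantity
$$h(m,n)=\mathbb E\,\frac{(W_n-W_m)^2}{W_n+W_m},$$
and show that it is always summable over geometric scales in weak disorder (Section 2). This controls the effect of the environment over any bounded number of scales around time $n$.

Much earlier times are handled by an almost sure tightness estimate (Section 3), and much later times by the ergodic theorem (Section 5). No rate of convergence for $W_n$ is used.

Besides textbook probability and the facts stated after (A), we use two classical results.

* **Harris' inequality.** Two nondecreasing functions of countably many independent real variables, one bounded and one integrable, have nonnegative covariance.
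* **The lattice local limit theorem** [Rv]. Assume (A). Let $\Lambda$ be the group generated by the differences of possible values of $X_1$, and let $x_0$ be one such value. Then $Z_1$ has a uniformly continuous density $q$, and
$$\sup_{x\in nx_0+\Lambda}\Big|a_n^dP(X_n=x)-[\mathbb Z^d:\Lambda]\,q\big((x-nb)/a_n\big)\Big|\to0.$$

The second result is needed only through its consequence
$$\varpi(\varepsilon):=\limsup_{n\to\infty}\ \sup_{z\in\Lambda,\ |z|\le\varepsilon a_n}\ \sum_x|P(X_n=x)-P(X_n=x+z)|\ \xrightarrow[\varepsilon\to0]{}\ 0.\tag{1.1}$$
To obtain (1.1), apply the local limit theorem for $|x-nb|\le Ra_n$, and bound the rest of the sum by tightness of $S_n/a_n$.

## 2. Summable estimates

Weak disorder is assumed from now on. We write
$$t_j=4^j,\qquad W^*=\sup_NW_N,\qquad W_N(A)=W_N(\mathbf 1_A),\qquad W_N(f;A)=W_N(f\mathbf 1_A).$$
Let $\mathcal F_k$ be the $\sigma$-field of the environment up to time $k$. For every bounded $f$, the sequence $W_N(f)$ is an $(\mathcal F_N)$-martingale with mean $Ef$.

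On the path space, let $\mathcal H_k=\sigma(X_1,\dots,X_k)$, let $\vartheta_kX=(X_{k+i}-X_k)_{i\ge0}$, and let $\mathcal G_k=\sigma(\vartheta_kX)$. If $f$ is $\mathcal G_k$-measurable, then $W_N(f)=W_N\,Ef$ for $N\le k$.

Let $W_N^{k,x}(\cdot)$ be defined like $W_N(\cdot)$, but in the environment $(\zeta_{k+i,x+y})_{i,y}$. It is a copy of $W_N(\cdot)$ that is independent of $\mathcal F_k$. For bounded $\mathcal H_k$-measurable $F$, the Markov property gives
$$W_{k+n}(F\cdot f\circ\vartheta_k)=\sum_xW_k(F;X_k=x)\,W_n^{k,x}(f).\tag{2.1}$$

### 2.1 The maximum and the infinite-volume measure

The first lemma is due to Junk [J1]. We include the argument because we need it under our weaker hypotheses.

**Lemma 2.1.** $\mathbb EW^*<\infty$.

*Proof.* Let $p=\mathbb E[W_\infty\wedge1]>0$. On $\{W_k>0\}$, (2.1) and Fatou's lemma give
$$W_\infty/W_k\ge\sum_xP_k^\zeta(X_k=x)W_\infty^{k,x}.$$
By concavity, $\mathbb E[(W_\infty/W_k)\wedge1\mid\mathcal F_k]\ge p$. Hence $\mathbb P(W_\infty>pW_k/2\mid\mathcal F_k)\ge p/2$ on that event. Decomposing according to the first $k$ with $W_k>t$, we get
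$$\mathbb P(W_\infty>pt/2)\ge\tfrac p2\,\mathbb P(W^*>t).$$
Integrating over $t>0$ gives $\mathbb EW^*\le4/p^2$. ∎

Thus $W_N\to W_\infty$ in $L^1$. The inequality $W_\infty\ge\sum_xW_1(X_1=x)W_\infty^{1,x}$ is an almost sure equality, because both sides have mean one. The same holds in every shifted environment. Consequently the formulas
$$W_\infty(f)=\sum_xW_k(f;X_k=x)\,W_\infty^{k,x},\qquad f\text{ bounded and }\mathcal H_k\text{-measurable},\tag{2.2}$$
are almost surely consistent in $k$. They define a measure $W_\infty(\cdot)$ on $\Omega$ of mass $W_\infty$, whose normalization is $P^\zeta_\infty$. For $f$ as in (2.2), we have $\mathbb E[W_\infty(f)\mid\mathcal F_N]=W_N(f)$.

### 2.2 Finite Hellinger variation

For $u,v\ge0$, let $H(u,v)=(v-u)^2/(u+v)$, with $H(0,0)=0$. Thus $h(m,n)=\mathbb EH(W_m,W_n)$.

**Lemma 2.2.** *Every nonnegative martingale $(M_k)$ satisfies*
$$\sum_k\mathbb EH(M_k,M_{k+1})\le8\,\mathbb E\sup_kM_k.$$
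*Consequently, if $L\ge1$ and the deterministic integers $m_j,n_j$ satisfy $t_j\le m_j\le n_j\le t_{j+L}$, then*
$$\sum_{j\ge0}h(m_j,n_j)\le8L\,\mathbb EW^*.\tag{2.3}$$

*Proof.* For $t>0$, let $\psi_t(u)=t^2/(t+u)\in(0,t]$ and
$$R_t(u,v):=\psi_t(v)-\psi_t(u)-\psi_t'(u)(v-u)=\frac{t^2(v-u)^2}{(t+u)^2(t+v)}\ge0.$$
Let $\tau=\inf\{k:M_k\ge t\}$. By the martingale property and telescoping,
$$\sum_{k<n}\mathbb E[R_t(M_k,M_{k+1});M_k\ge t]\le\sum_{k<n}\mathbb E[\psi_t(M_{k+1})-\psi_t(M_k);\tau\le k]\le t\,\mathbb P(\tau<\infty).$$
Integrate against $dt/t$ and let $n\to\infty$. The right side gives $\mathbb E\sup_kM_k$. On the left side, for $u>0$,
$$\int_0^uR_t(u,v)\frac{dt}t\ge\frac{(v-u)^2}{4u^2(u+v)}\int_0^ut\,dt=\frac{H(u,v)}8.$$
If $M_k=0$, then $M_{k+1}=0$ almost surely. This proves the first claim.

For (2.3), split the indices $j$ into residue classes modulo $L$. Within a class we have $m_j\le n_j\le m_{j+L}\le\cdots$. Apply the first claim to $W$ sampled at these times. ∎

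For $0<\delta\le1$ we have the elementary bound
$$(|v-u|-\delta u)_+\le\tfrac2\delta H(u,v).\tag{2.4}$$
Indeed, let $s=|v-u|\ge\delta u$. Then $u+v\le2u+s\le\frac2\delta(s+\delta u)$, so $(s-\delta u)(u+v)\le\frac2\delta s^2$.

### 2.3 Comparison with the total mass

The next proof extends Lacoin's correlation argument [L, Lemma 2.1] from the absolute value to other convex functions.

**Lemma 2.3.** *For measurable $g:\Omega\to[0,1]$, $m\le n<\infty$ and $0<\delta\le1$,*
$$\mathbb E\big(|W_n(g)-W_m(g)|-\delta W_m\big)_+\le\tfrac2\delta h(m,n).$$

*Proof.* Condition on $\mathcal F_m$. Set
$$U=W_n(g)-W_m(g),\qquad V=W_n(1-g)-W_m(1-g).$$
Both are centered, integrable, nondecreasing functions of the remaining weights.

The function $\Phi(u)=(|u|-\delta W_m)_+$ is convex, and its right derivative $\Phi'$ is bounded and nondecreasing. We have $\Phi(U+V)\ge\Phi(U)+\Phi'(U)V$, and Harris' inequality gives $\mathbb E[\Phi'(U)V\mid\mathcal F_m]\ge0$. Therefore $\mathbb E\Phi(U)\le\mathbb E\Phi(W_n-W_m)$. Now apply (2.4). ∎

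For bounded $f:\Omega\to\mathbb R$, define
$$D_n(f)=\mathbb E\big[(W_n(f))_+\big].$$
This functional is monotone, subadditive and positively homogeneous in $f$, and it is nondecreasing in $n$. Doob's inequality gives, for $s>0$,
$$\mathbb P\Big(\max_{N\le n}W_N(f)>s\Big)\le D_n(f)/s.\tag{2.5}$$

**Lemma 2.4.** *If $g:\Omega\to[0,1]$ is $\mathcal G_m$-measurable, $m\le n$ and $0<\varepsilon\le1$, then*
$$D_n(g-Eg-\varepsilon)\le\tfrac8\varepsilon h(m,n).$$

*Proof.* Put $\gamma=Eg+\varepsilon$. If $\gamma\ge1$, the left side is zero. Otherwise, since $W_m(g)=W_mEg$,
$$\begin{aligned}W_n(g-\gamma)&=W_n(g)-W_m(g)-\gamma(W_n-W_m)-\varepsilon W_m\\&\le\big(|W_n(g)-W_m(g)|-\tfrac\varepsilon2W_m\big)_++\big(|W_n-W_m|-\tfrac\varepsilon2W_m\big)_+.\end{aligned}$$
Apply Lemma 2.3 to $g$ and to the constant $1$. ∎

## 3. Almost sure tightness

In Sections 3–5 we assume (A). Write $\rho_j=a_{t_j}$ and $S_n^*=\max_{k\le n}|S_k|$. Since $\rho_{j+1}/\rho_j\to4^{1/\alpha}\ge2$, there is $C_0<\infty$ such that
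$$\rho_i\le C_0(2/3)^r\rho_{i+r}\qquad(i,r\ge0).\tag{3.1}$$

**Proposition 3.1.** *Almost surely, for every $\varepsilon>0$,*
$$\lim_{L\to\infty}\limsup_{j\to\infty}W_{t_j}\big(S^*_{t_j}>\varepsilon\rho_{j+L}\big)=0.$$

The difficulty is that small errors from many earlier scales could add up. The next lemma rules this out. Its key step, that two separated exceptional events are too costly, is in the spirit of the Hoffmann-Jørgensen inequality.

**Lemma 3.2.** *For $i,l\ge2$, let $B_{i,l}\subset\Omega$ be an event determined by the increments $X_k-X_{k-1}$ with $t_{i-1}<k\le t_i$. Suppose that $B_{i,l+1}\subset B_{i,l}$ and $P(B_{i,l})\le2^{-l}$. Then, almost surely,*
$$\lim_{L\to\infty}\limsup_{j\to\infty}\sum_{l=L}^{j-2}\max_{N\le t_j}W_N(B_{j-l,l})=0.$$

*Proof.* Let $\delta_l=2^{-l/6}$, so that $2^{-l}\le\delta_l/2$ for $l\ge2$. Set
$$Y_{i,l}=\max_{N\le t_{i+1}}W_N(B_{i,l}),\qquad\bar Y_{i,l}=\max_{N\le t_{i+l}}W_N(B_{i,l}).$$
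The sum in the statement is $\sum_{l=L}^{j-2}\bar Y_{j-l,l}$.

*Step 1: times after $t_{i+1}$.* Write $B=B_{i,l}$. By (2.1) at time $t_i$, and then (2.4) with $\delta=1$,
$$\mathbb E\big(W_{t_{i+l}}(B)-2W_{t_{i+1}}(B)\big)_+\le P(B)\,\mathbb E\big(W_{t_{i+l}-t_i}-2W_{3t_i}\big)_+\le2^{1-l}h(3t_i,t_{i+l}-t_i).$$
Apply Doob's inequality to the martingale $W_N(B)-2W_{t_{i+1}}(B)$, $N\ge t_{i+1}$, and sum over $i$ using (2.3). This gives
$$\sum_{i,l}\mathbb P(\bar Y_{i,l}>2Y_{i,l}+\delta_l)\le8\,\mathbb EW^*\sum_l l\,2^{1-l}\delta_l^{-1}<\infty.$$
Hence, almost surely,
$$\bar Y_{i,l}\le2Y_{i,l}+\delta_l\quad\text{for all but finitely many pairs }(i,l).\tag{3.2}$$

*Step 2: bad pairs.* Let $m=t_{i-2}$, so that $t_{i+1}=64m$. Call $(i,l)$ *bad* if
$$\max_{m\le N\le64m}W_N(\mathbf 1_{B_{i,l}}-\delta_l)>\delta_lW_m,$$
and *good* otherwise. Being bad is an $\mathcal F_{t_{i+1}}$-measurable event, and it cannot occur when $W_m=0$. For $N\le m$ we have $W_N(B_{i,l})=P(B_{i,l})W_N$. Therefore
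$$(i,l)\text{ good}\quad\Longrightarrow\quad Y_{i,l}\le2\delta_lW^*.\tag{3.3}$$

Write $\mathbf 1_{B_{i,l}}=g\circ\vartheta_m$, where $g$ is $\mathcal G_{3m}$-measurable and $Eg\le2^{-l}$. By (2.1),
$$\mathbb E\big[(W_{64m}(\mathbf 1_{B_{i,l}}-\delta_l))_+\mid\mathcal F_m\big]\le W_m\,D_{63m}(g-\delta_l).$$
Clearly $D_{63m}(g-\delta_l)\le Eg\le2^{-l}$. Lemma 2.4 with $\varepsilon=\delta_l/2$ also gives $D_{63m}(g-\delta_l)\le16v_i/\delta_l$, where $v_i=h(3t_{i-2},63t_{i-2})$. By (2.3), $\sum_iv_i<\infty$.

The conditional Doob inequality now yields the deterministic bound
$$\mathbb P\big((i,l)\text{ bad}\mid\mathcal F_{t_{i-2}}\big)\le q_{i,l}:=\min\Big(\frac{2^{-l}}{\delta_l},\frac{16v_i}{\delta_l^2}\Big)\le4\sqrt{v_i}\;2^{-l/4}.\tag{3.4}$$
The last inequality bounds the minimum by the geometric mean.

*Step 3: few pairs are bad.* Almost surely, the following hold.

* (a) For each $l$, only finitely many pairs $(i,l)$ are bad.
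* (b) For each $i$, only finitely many pairs $(i,l)$ are bad.
* (c) For all large $j$, at most three pairs with $i+l=j$ are bad.

Statements (a) and (b) follow from the Borel–Cantelli lemma and the two terms of the minimum in (3.4).

For (c), note that among four bad pairs with $i+l=j$, two have first coordinates satisfying $i'\ge i+3$. Then $t_{i+1}\le t_{i'-2}$. By (3.4), the probability that two given such pairs are both bad is at most $q_{i,j-i}\,q_{i',j-i'}$. By Cauchy–Schwarz, the probability of four bad pairs with $i+l=j$ is therefore at most
$$\Big(\sum_{l=2}^{j-2}q_{j-l,l}\Big)^2\le16\Big(\sum_{l\ge2}2^{-l/4}\Big)\sum_{l=2}^{j-2}2^{-l/4}v_{j-l}.$$
This is summable in $j$, which proves (c).

*Step 4: conclusion.* Fix $L\ge2$. By (a), there is $i_0$ such that $(i,L)$ is good for all $i\ge i_0$. By (b), for large $j$, every bad pair with $i+l=j$ has $i\ge i_0$. If such a pair has $l\ge L$, the nesting of the events and (3.3) give $Y_{i,l}\le Y_{i,L}\le2\delta_LW^*$. Together with (c) and (3.3), this shows that for large $j$,
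$$\sum_{l=L}^{j-2}Y_{j-l,l}\le2W^*\Big(3\delta_L+\sum_{l\ge L}\delta_l\Big).$$
For large $j$, (3.2) applies to every pair with $i+l=j$. Letting $j\to\infty$ and then $L\to\infty$ completes the proof. ∎

*Proof of Proposition 3.1.* By the invariance principle under $P$, there is $R$ such that $P(S^*_{t_j}\le R\rho_j)\ge1/2$ for all $j$. Cutting $[0,t_{i+r}]$ into $4^r$ intervals of length $t_i$ gives
$$P(S^*_{t_i}\le2R\rho_{i+r})^{4^r}\ge P(S^*_{t_{i+r}}\le R\rho_{i+r})\ge\tfrac12.$$
Thus $P(S^*_{t_i}>2R\rho_{i+r})\le4^{-r}$. It follows that Lemma 3.2 applies to the events
$$B_{i,l}=\Big\{\max_{t_{i-1}\le k\le t_i}|S_k-S_{t_{i-1}}|>2R\rho_{i+\lceil l/2\rceil}\Big\}.$$

Suppose that none of the events $B_{j-l,l}$, $L\le l\le j-2$, occurs. Then (3.1) gives
$$S^*_{t_{j-L}}\le S^*_{t_1}+\varepsilon_L\rho_j,\qquad\text{where }\ \varepsilon_L=2RC_0\sum_{l\ge L}(2/3)^{\lfloor l/2\rfloor}.$$
For $L$ large enough that $\varepsilon_L\le\varepsilon/2$, we obtain
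$$W_{t_{j-L}}(S^*_{t_{j-L}}>\varepsilon\rho_j)\le\sup_NW_N(S^*_{t_1}>\varepsilon\rho_j/2)+\sum_{l=L}^{j-2}\max_{N\le t_j}W_N(B_{j-l,l}).$$
The first term on the right is nonincreasing in $j$, and it tends to zero in probability by (2.5). So it tends to zero almost surely. Lemma 3.2 handles the sum. ∎

## 4. Convergence along the sequence $t_j$

Equip $\mathbb D$ with the usual Skorokhod metric, which is bounded by the uniform distance.

**Proposition 4.1.** *Let $\varphi:\mathbb D\to[0,1]$ be Lipschitz, and let $g_j=\varphi(X^{(t_j)})$. Then $W_{t_j}(g_j)\to W_\infty\mathbf E[\varphi(Z)]$ almost surely.*

*Proof.* Fix $L\ge1$, and write $m=t_{j-L}$ for $j\ge L$. By Lemma 2.3 and (2.3), for every $\delta\in(0,1]$,
$$\sum_{j\ge L}\mathbb E\big(|W_{t_j}(g_j)-W_m(g_j)|-\delta W_m\big)_+<\infty.$$
Since $W^*<\infty$ and $\delta$ is arbitrary, $W_{t_j}(g_j)-W_m(g_j)\to0$ almost surely.

Define $\tilde g_j$ like $g_j$, with $S_k$ replaced by $S_k-S_{k\wedge m}$. It is $\mathcal G_m$-measurable, so $W_m(\tilde g_j)=W_mE\tilde g_j$. If $\ell$ is the Lipschitz constant of $\varphi$, then
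$$|g_j-\tilde g_j|\le\ell\varepsilon+\mathbf 1\{S_m^*>\varepsilon\rho_j\}.$$
Combining these facts,
$$\limsup_j|W_{t_j}(g_j)-W_\infty Eg_j|\le2\ell\varepsilon W_\infty+\limsup_j\Big[W_m(S_m^*>\varepsilon\rho_j)+W_\infty P(S_m^*>\varepsilon\rho_j)\Big].$$
As $L\to\infty$, the last term tends to zero, by Proposition 3.1, by (3.1), and by tightness of $S_n^*/a_n$ under $P$. Now let $\varepsilon\to0$ and use $Eg_j\to\mathbf E[\varphi(Z)]$. ∎

## 5. Arbitrary polymer lengths

**Proposition 5.1.** *For each $j$, let $g_j:\Omega\to[0,1]$ be $\mathcal H_{t_j}$-measurable. Then $W_\infty(g_j)-W_{t_j}(g_j)\to0$ almost surely.*

*Proof. Step 1: an ergodic average.* We use the standard device of the environment seen from the particle (see [Mo] for its use with polymers). Consider the probability measure and the shift
$$Q(d\zeta,dX)=\mathbb P(d\zeta)\,W_\infty(dX),\qquad\Theta(\zeta,X)=\big((\zeta_{1+k,X_1+x})_{k,x},\,\vartheta_1X\big).$$
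By (2.2), the image under $\vartheta_1$ of $W_\infty(\,\cdot\,;X_1=x)$ is $P(X_1=x)\,\zeta_{1,x}\,W_\infty^{1,x}(\cdot)$. The weight $\zeta_{1,x}$ has mean one and is independent of the environment shifted by $(1,x)$. Hence $\Theta$ preserves $Q$.

The sequence $\xi_k=W_\infty^{k,X_k}=\xi_0\circ\Theta^k$ is therefore stationary under $Q$. By Birkhoff's theorem, for each integer $K\ge1$,
$$\frac1n\sum_{k=1}^n\mathbf 1\{\xi_k>K\}\to\Gamma_K\qquad Q\text{-a.s.}$$
The $Q$-mean of $\Gamma_K$ is $\mathbb E[W_\infty;W_\infty>K]$. By Fubini's theorem and bounded convergence, $\mathbb P$-almost surely,
$$\frac1n\sum_{k=2n+1}^{3n}W_\infty(\xi_k>K)\to\gamma_K:=W_\infty(\Gamma_K).\tag{5.1}$$
The variables $\gamma_K$ are nonincreasing in $K$, and $\mathbb E\gamma_K\to0$. Thus $\gamma_K\to0$ almost surely.

*Step 2: truncation.* Fix integers $K,L\ge1$ and a rational $\varepsilon>0$. Write
$$m=t_j,\qquad n=t_{j+L},\qquad I_j=\{2n+1,\dots,3n\},\qquad u_k(x)=W_\infty^{k,x}\wedge K.$$
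In the rest of the proof, $g$ stands for either $g_j$ or the constant $1$. Set
$$A_j(g)=\frac1n\sum_{k\in I_j}W_k\big(g\,u_k(X_k)\big),\qquad A_j'(g)=\frac1n\sum_{k\in I_j}W_m\big(g\,u_k(X_k)\big).$$
For $k\ge m$, (2.2) gives $0\le W_\infty(g)-W_k(g\,u_k(X_k))\le W_\infty(\xi_k>K)$. By (5.1),
$$\limsup_j|W_\infty(g)-A_j(g)|\le\gamma_K.\tag{5.2}$$

*Step 3: removing the environment between times $m$ and $k$.* The random function $u_k$ is independent of $\mathcal F_k$. We may therefore condition on it and apply Lemma 2.3 to $g\,u_k(X_k)/K$. Averaging over $k$ and using convexity,
$$\mathbb E\big(K^{-1}|A_j(g)-A_j'(g)|-\delta W_m\big)_+\le\frac2\delta\max_{k\in I_j}h(t_j,k).$$
Since $I_j\subset[t_j,t_{j+L+1}]$, the right side is summable in $j$ by (2.3). As $\delta$ is arbitrary,
$$A_j(g)-A_j'(g)\to0\quad\text{almost surely.}\tag{5.3}$$

*Step 4: smoothing by the free walk.* Since $g$ is $\mathcal H_m$-measurable, $A_j'(g)=W_m(g\,U_j(X_m))$, where
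$$U_j(y)=\frac1n\sum_{k\in I_j}E[u_k(y+X_{k-m})]\in[0,K].$$
Let $\mathcal Y_j$ be the set of possible values $y$ of $X_m$ with $|y-mb|\le\varepsilon a_n$. Any two of its points differ by an element of $\Lambda$ of norm at most $2\varepsilon a_n$. Moreover $k-m\ge n$ for $k\in I_j$, and convolution with a probability measure contracts $\ell^1$ distances. By the definition of $\varpi$ in (1.1), the oscillation of $U_j$ on $\mathcal Y_j$ is at most $K(\varpi(2\varepsilon)+o(1))$ as $j\to\infty$.

Let $c_j$ be the value of $U_j$ at some point of $\mathcal Y_j$, or $0$ if this set is empty. It does not depend on $g$, and
$$|A_j'(g)-c_jW_m(g)|\le K(\varpi(2\varepsilon)+o(1))W_m+KW_m(S_m^*>\varepsilon a_n).$$
Together with (5.2) and (5.3), this gives, for both choices of $g$,
$$\limsup_j|W_\infty(g)-c_jW_m(g)|\le\mathcal E:=\gamma_K+K\varpi(2\varepsilon)W_\infty+K\limsup_jW_{t_j}(S^*_{t_j}>\varepsilon\rho_{j+L}).$$
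The choice $g=1$ shows that $\limsup_j|1-c_j|W_m\le\mathcal E$. The choice $g=g_j$ then gives
$$\limsup_j|W_\infty(g_j)-W_{t_j}(g_j)|\le2\mathcal E.$$
Let $L\to\infty$, then $\varepsilon\to0$, then $K\to\infty$. By Proposition 3.1, (1.1) and Step 1, $\mathcal E$ tends to zero. ∎

### Proof of Theorem 1

*Uniformity in $N$.* Let $\varphi$ and $g_j$ be as in Proposition 4.1, and set $f_j=g_j-\mathbf E[\varphi(Z)]$. By Propositions 4.1 and 5.1, the variables $V_j=\sup_{i\ge j}|W_\infty(f_i)|$ decrease to zero almost surely. Since $V_j\le W_\infty$, we also have $\mathbb EV_j\to0$. Now
$$\sup_{0\le N\le\infty}|W_N(f_j)|\le\sup_{0\le N\le\infty}\mathbb E[V_j\mid\mathcal F_N].$$
The right side is nonincreasing in $j$, and it tends to zero in probability by Doob's inequality. So it tends to zero almost surely. (This is the argument of Hunt's lemma.)

On $\{W_\infty>0\}$ we have $\inf_NW_N>0$, because zero is absorbing for $W_N$. Hence, almost surely on that event,
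$$\sup_{0\le N\le\infty}\big|E_N^\zeta[\varphi(X^{(t_j)})]-\mathbf E[\varphi(Z)]\big|\to0.\tag{5.4}$$
Since $\mathbb D$ is separable, some countable family of $[0,1]$-valued Lipschitz functions determines weak convergence. Fix an environment for which (5.4) holds for every member of that family.

*From $t_j$ to all $n$.* Let $n_r\to\infty$ and $N_r\in\{0,1,\dots,\infty\}$ be arbitrary sequences. It suffices to show that, along a subsequence, the law of $X^{(n_r)}$ under $P^\zeta_{N_r}$ converges to that of $Z$.

Choose $j_r$ with $s_r=n_r/t_{j_r}\in(1/16,1/4]$, and pass to a subsequence along which $s_r\to s$. By (5.4), the law of $X^{(t_{j_r})}$ under $P^\zeta_{N_r}$ converges to that of $Z$. By the definition of $X^{(n)}$ and regular variation,
$$X^{(n_r)}_t=\frac{\rho_{j_r}}{a_{n_r}}X^{(t_{j_r})}_{s_rt},\qquad\frac{\rho_{j_r}}{a_{n_r}}\to s^{-1/\alpha}.$$
If $w_r\to w$ in $\mathbb D$ and $w$ is continuous at $s$, then $w_r(s_r\,\cdot)\to w(s\,\cdot)$ in $\mathbb D$. The process $Z$ is almost surely continuous at $s$. By the extended continuous mapping theorem, $X^{(n_r)}$ converges in law to $(s^{-1/\alpha}Z_{st})_{t\in[0,1]}$, which has the law of $Z$. ∎

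## 6. The Gaussian bound

We first show that $D_n$ behaves well under the strong Markov property.

**Lemma 6.1.** *Let $T$ be a $P$-a.s. finite stopping time of the walk. Let $f\ge0$ be bounded and $\mathcal H_T$-measurable, with $Ef\le\mu$. Define*
$$\sigma_0=0,\qquad\sigma_{i+1}=\sigma_i+T\circ\vartheta_{\sigma_i},\qquad\Pi_r=\prod_{i=0}^{r-1}f\circ\vartheta_{\sigma_i}.$$
*Then, for all $r\ge1$ and $n\ge0$,*
$$D_n(\Pi_r-\mu^r)\le r\mu^{r-1}D_n(f-\mu).$$

*Proof.* Let $\sigma$ be an a.s. finite stopping time, let $F\ge0$ be bounded and $\mathcal H_\sigma$-measurable, and let $G$ be bounded. Then
$$W_n(F\cdot G\circ\vartheta_\sigma)=\sum_{k\le n}\sum_xW_k(F;\sigma=k,X_k=x)\,W^{k,x}_{n-k}(G)+W_n(F;\sigma>n)\,EG.$$
Take positive parts and expectations. Both $D_{n-k}(G)$ and $(EG)_+=D_0(G)$ are at most $D_n(G)$, so
$$D_n(F\cdot G\circ\vartheta_\sigma)\le E[F]\,D_n(G).$$
Apply this bound to each term of the identity
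$$\Pi_r-\mu^r=\sum_{i=0}^{r-1}\mu^{r-1-i}\,\Pi_i\cdot(f-\mu)\circ\vartheta_{\sigma_i},$$
where $\Pi_0=1$, and use $E\Pi_i\le\mu^i$. ∎

### Proof of Theorem 2

Now $S=X$ is the simple random walk. Let $\eta=1/64$, and let $\kappa$ be the least positive integer with $4d/\kappa^2\le\eta/2$. Since $E|X_n|^2\le dn$, Doob's inequality gives
$$P(S_n^*\ge\kappa\sqrt n/2)\le\eta/2\qquad(n\ge1).\tag{6.1}$$
Set
$$T_j=\min\{k:|X_k|=\kappa2^j\},\qquad F_j=\{T_j\le t_j\}.$$
By (6.1), $P(F_j)\le\eta/2$. Let $\sigma^j_r$ be the iterates of $T_j$, as in Lemma 6.1. We call the intervals between them *crossings*. By the triangle inequality, $|X_k|<r\kappa2^j$ for $k<\sigma_r^j$. Hence
$$\{S_n^*\ge r\kappa2^j\}\subset\{\sigma_r^j\le n\}.\tag{6.2}$$

*Step 1: a summable estimate for one crossing.* For $0\le j\le J$, let $e(j,J)=D_{t_J}(\mathbf 1_{F_j}-\eta)$, which is at most $1$. We claim that, for some $C<\infty$,
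$$\sum_{j\ge0}e(j,j+s)\le C(1+s)\qquad(s\ge0).\tag{6.3}$$

For $j\ge2$, let
$$G_j=\Big\{\max_{t_{j-2}\le k\le t_j}|X_k-X_{t_{j-2}}|\ge\kappa2^{j-1}\Big\},\qquad\Pi=\mathbf 1_{F_{j-2}}\cdot\mathbf 1_{F_{j-2}}\circ\vartheta_{T_{j-2}}.$$
The event $G_j$ belongs to $\mathcal G_{t_{j-2}}$, and $P(G_j)\le\eta/2$ by (6.1). On $F_j\setminus G_j$ we have $S^*_{t_{j-2}}\ge2\kappa2^{j-2}$, which forces $\Pi=1$ by (6.2). Since $\eta^2\le\eta/4$,
$$\mathbf 1_{F_j}-\eta\le(\Pi-\eta^2)+\big(\mathbf 1_{G_j}-P(G_j)-\eta/4\big).$$
Lemma 6.1 with $r=2$ and Lemma 2.4 now give
$$e(j,J)\le2\eta\,e(j-2,J)+\frac{32}\eta h(t_{j-2},t_J).$$
Iterating,
$$e(j,j+s)\le(2\eta)^{\lfloor j/2\rfloor}+\frac{32}\eta\sum_{l=1}^{\lfloor j/2\rfloor}(2\eta)^{l-1}h(t_{j-2l},t_{j+s}).$$
By (2.3), $\sum_{j\ge2l}h(t_{j-2l},t_{j+s})\le8(s+2l)\,\mathbb EW^*$. Summing over $j$ proves (6.3).

*Step 2: many crossings.* For $j,s\ge0$, let $r=r_s=2\cdot4^s$ and
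$$\mathcal A_{j,s}=\{S^*_{t_{j+s}}\ge r\kappa2^j\}.$$
On this event, (6.2) gives $\sigma_r^j\le t_{j+s}=(r/2)\,t_j$. So at most $r/2$ of the first $r$ crossings last longer than $t_j$.

Apply Lemma 6.1 with $T=T_j$, $f=\eta+\mathbf 1_{F_j}$ and $\mu=2\eta$. On $\mathcal A_{j,s}$ we have $\Pi_r\ge\eta^{r/2}$. Since $2\sqrt\eta=1/4$,
$$\mathbf 1_{\mathcal A_{j,s}}-4^{-r}\le\eta^{-r/2}\big(\Pi_r-(2\eta)^r\big).$$
As $f-\mu=\mathbf 1_{F_j}-\eta$, the lemma gives
$$D_{t_{j+s}}(\mathbf 1_{\mathcal A_{j,s}}-4^{-r})\le32\,r\,4^{-r}e(j,j+s).$$
By (2.5) and (6.3),
$$\sum_{j,s\ge0}\mathbb P\Big(\max_{N\le t_{j+s}}W_N(\mathbf 1_{\mathcal A_{j,s}}-4^{-r_s})>2^{-r_s}\Big)\le32C\sum_{s\ge0}(1+s)\,r_s2^{-r_s}<\infty.$$
Apply the Borel–Cantelli lemma, and use $W_N(\mathcal A_{j,s})\le W^*$ for the finitely many exceptional pairs. Almost surely there is $C_1(\zeta)<\infty$ such that
$$W_N(\mathcal A_{j,s})\le C_1(\zeta)\,2^{-r_s}\qquad\text{for all }j,s\ge0\text{ and }N\le t_{j+s}.\tag{6.4}$$

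*Step 3: conclusion.* The event in (i) is impossible if $R>\sqrt n$, and the range $R<4\kappa$ can be absorbed in $C(\zeta)$. So let $4\kappa\le R\le\sqrt n$. Choose $J$ and $s\ge0$ with
$$t_{J-1}<n\le t_J,\qquad4\kappa2^s\le R<8\kappa2^s.$$
Then $s\le J$ and $R\sqrt n\ge2\kappa2^{s+J}=r_s\kappa2^{J-s}$. Therefore $\{S_n^*\ge R\sqrt n\}\subset\mathcal A_{J-s,s}$. Also $r_s\ge R^2/(32\kappa^2)$. By (6.4), on $\{W_\infty>0\}$,
$$P_n^\zeta(S_n^*\ge R\sqrt n)\le\frac{C_1(\zeta)}{\inf_NW_N}\,2^{-R^2/(32\kappa^2)}.$$
This proves (i) with $c=(\log2)/(32\kappa^2)$.

For (ii), the uniform distance between $\bar X^{(n)}$ and $X^{(n)}$ is at most $n^{-1/2}$, and the $J_1$ topology restricted to continuous paths is the uniform topology. Theorem 1 thus shows that the law of $\bar X^{(n)}$ under $P_n^\zeta$ converges weakly to that of $B$ in $C([0,1],\mathbb R^d)$. By (i), the variables $\varphi(\bar X^{(n)})$ are uniformly integrable under the measures $P_n^\zeta$. This proves (ii). ∎
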